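# The two-dimensional Ising–Kac model with Kawasaki dynamics converges to the stochastic Cahn–Hilliard equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Giacomin, Lebowitz and Presutti conjectured that the near-critical fluctuations of the Ising–Kac model with spin-exchange dynamics solve the conservative stochastic Cahn–Hilliard equation. We prove this on the two-dimensional torus, where the equation is singular and must be renormalised. The result covers the whole critical window, general reversible rates, and deterministic initial configurations out of equilibrium.

## 1. Introduction

### Previous results

For the non-conservative (Glauber) dynamics, convergence to the dynamical $\Phi^4$ model is known in dimensions one [BPRS, FR], two [MW] and three [GMW].

For the conservative (Kawasaki) dynamics, the conjecture is due to [GLP]. All convergence results known to me are one-dimensional. Iberti [I] obtained partial results, and Wu [W] treated a fluctuating-hydrodynamics SPDE in place of the spin system. The strongest result is Zhang's [Z], which treats the one-dimensional spin system under a sign condition on the linear coefficient. No renormalisation is needed there.

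In two dimensions, Röckner, Yang and Zhu [RYZ] solved the limiting equation and left its derivation from the spin system to future work. Yamazaki [Y] obtains global weak solutions and local mild solutions.

The new result here is the two-dimensional derivation. The proof also gives global mild solutions for the data considered (Proposition 10). Dimension three is not treated.

### The model

Let $\Lambda=(\mathbb Z/N\mathbb Z)^2$, $\gamma=N^{-1/2}$ and $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. Fix an even, nonnegative $K\in C_c^\infty(\mathbb R^2)$ with $\int K=1$ and $\int u_iu_jK=2\delta_{ij}$. Put $K_\gamma=\gamma^{-2}K(\cdot/\gamma)$ and $\hat K(p)=\int K(u)e^{-ip\cdot u}du$. Frequencies $k$ range over $2\pi\mathbb Z^2$. For $A\in\mathbb R$ set
$$
\mathfrak c_\gamma=\sum_{k\ne0}\frac{\gamma^2\hat K(\gamma k)^2}{1-\hat K(\gamma k)}\asymp\log\frac1\gamma,\qquad \beta=1+\gamma^2\big(\mathfrak c_\gamma+K(0)+A\big).
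$$
With $J(x)=\beta\gamma^2K(\gamma x)$, the unnormalised Gibbs weight of $\sigma\in\{\pm1\}^\Lambda$ is
$$
\mu(\sigma)=\exp\Big(\tfrac12\sum_{x,y}J(x-y)\sigma_x\sigma_y\Big).
$$

Let $\sigma^b$ be $\sigma$ with the spins on the nearest-neighbour bond $b$ exchanged. The process $\sigma(s)$ jumps to $\sigma^b$ at rate
$$c_b=\Phi\big(\log(\mu(\sigma^b)/\mu(\sigma))\big).$$
Here $\Phi>0$ is locally Lipschitz, $\Phi(0)=1$ and $\Phi(r)=e^r\Phi(-r)$. This includes the Metropolis and heat-bath rules. The fluctuation field on $\mathbb T^2$ is
$$
X[\sigma](u)=\gamma^3\sum_xK_\gamma(u-\gamma^2x)\sigma_x,\qquad X_\gamma(t)=X[\sigma(\gamma^{-6}t)].
$$

Let $r(Q)$ be the number of sites on the longer side of a lattice rectangle $Q$, and put
$$
\operatorname{disc}(\sigma)=\max_{r(Q)\le1/\gamma}\ \frac1{r(Q)}\Big|\sum_{x\in Q}\sigma_x\Big|.
$$
Write $\mathcal C^\alpha$ for the closure of smooth functions in $B^\alpha_{\infty,\infty}(\mathbb T^2)$.

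**Theorem 1.** *Let the initial configurations be deterministic. Suppose that, for every $\kappa>0$,*
$$
X_\gamma(0)\to X_0\ \text{ in }\mathcal C^{-\kappa},\qquad \operatorname{disc}(\sigma(0))=O(\gamma^{-\kappa}).\tag{H}
$$
*Then, for all $T,\kappa>0$, $X_\gamma$ converges in law in $D([0,T];\mathcal C^{-\kappa})$ to the solution of*
$$
\partial_tX=\Delta\big(-\Delta X+\tfrac13{:}X^3{:}-AX\big)+\sqrt2\,\nabla\!\cdot\xi,\qquad X(0)=X_0,\tag{1}
$$
*where $\xi$ is an $\mathbb R^2$-valued space-time white noise.*

The second condition in (H) excludes initial segregation below the interaction length. Every $X_0\in\bigcap_\kappa\mathcal C^{-\kappa}$ is attained. Indeed, independent spins with means $\gamma(K_\gamma*X_0)(\gamma^2x)$ satisfy (H) almost surely, by Hoeffding's inequality and Borel–Cantelli.

Equation (1) is understood as in [DD]. Let $H_n(\cdot,c)$ be the Hermite polynomials with variance $c$, so that $H_3(x,c)=x^3-3cx$. Let $\Pi_L$ be a smooth Fourier cutoff at frequency $L$, and let $\mathfrak c^L=\sum_{k\neq0}\Pi_L(k)^2|k|^{-2}$. Put
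$$
Z(t)=\sqrt2\int_0^te^{-(t-t')\Delta^2}\nabla\!\cdot\xi(dt'),\qquad \zeta=e^{-t\Delta^2}X_0+Z,\qquad z_n=\lim_{L\to\infty}H_n(\Pi_L\zeta,\mathfrak c^L).
$$
Then $X=\zeta+v$, where, with $\mathbf z=(z_1,z_2,z_3)$,
$$
v(t)=\int_0^te^{-(t-t')\Delta^2}\Delta F(\mathbf z,v)\,dt',\qquad F=\tfrac13v^3+z_1v^2+z_2v+\tfrac13z_3-A(z_1+v).\tag{2}
$$

### Method

Our plan resembles Cornalba's treatment of a nonlocal stochastic Cahn–Hilliard equation [C]. He identifies the law of the *data* of a path, meaning its initial value and its residual in the equation. He then inverts the data map deterministically, using an $H^{-1}$ estimate. For the spin system, Section 5 identifies the limit law of its residual in a nonlocal Cahn–Hilliard equation, together with Wick powers. Section 6 performs the inversion.

The main new estimate is Proposition 6, a second-order Boltzmann–Gibbs principle in the sense of [GJ]. It uses flows, as in [JM], but integrates by parts against the critical Gibbs weight itself. It needs no mixing property of that weight. We also use the entropy and Feynman–Kac method [KL], and the stopping argument and martingale-driven linear process of [MW].

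## 2. Notation and an a priori bound

Microscopic time is $s$, macroscopic time is $t=\gamma^6s$, and $S=\gamma^{-6}T$. Lattice norms use counting measure.

We write $a\prec b$ if $|a|\le C\gamma^{-c\eta}b$, where $c$ is a numerical constant and $C$ is independent of $\gamma$. Logarithms are absorbed by this notation. Finitely many values of $c$ occur, and we fix $\eta>0$ so small that always $c\eta<10^{-3}$. An event is *overwhelming* if its complement has probability $O(\gamma^n)$ for every $n$. "BDG" means the inequality bounding the $L^p$ norm of the supremum of a martingale by those of $\langle M\rangle^{1/2}$ and of its largest jump.

Bonds are oriented as $b=(x,y)$, with $y=x+e$ and $e\in\{e_1,e_2\}$. Put $\nabla_bf=f_y-f_x$ and $\operatorname{div}=-\nabla^*$. Let $h=J*\sigma$, so that $h_x=\beta\gamma X[\sigma](\gamma^2x)$. Define
$$
d_b=\nabla_b\sigma,\quad q_b=\sigma_x\sigma_y,\quad a_b=\nabla_bh,\quad \iota=J(0)-J(e),\quad g_b=a_b-\iota d_b.
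$$
Then $|\nabla^\alpha J|\lesssim\gamma^{2+|\alpha|}$, $\iota=O(\gamma^4)$ and $\sum J=1+O(\gamma^2\log\frac1\gamma)$. The function $g_b$ does not depend on $\sigma_x,\sigma_y$, and
$$
\log\frac{\mu(\sigma^b)}{\mu(\sigma)}=-d_bg_b,\qquad c_b=1+O(|g_b|)=1+O(\gamma).\tag{3}
$$
The dynamics reads
$$
d\sigma=\operatorname{div}(c_bd_b\,ds+dM_b),\qquad d\langle M_b\rangle=2c_b(1-q_b)\,ds.\tag{4}
$$
The martingales $M_b$ have jumps of size $2$ and no common jumps.

For $1\le r\le1/\gamma$, let $|f|_r=\sum_{\alpha\in\{0,1\}^2}r^{|\alpha|}|\nabla^\alpha f|$, and write $f^*=|f|_{1/\gamma}$. Tile $\Lambda$ by rectangles with sides comparable to, and at most, $r$. Summation by parts in both coordinates on each tile gives
$$
\Big|\sum_xf_x\sigma_x\Big|\lesssim\operatorname{disc}(\sigma)\,r^{-1}\big\||f|_r\big\|_1.\tag{5}
$$

Let $G=\{\operatorname{disc}\le\gamma^{-4\eta}\}$ and $G^+=\{\operatorname{disc}\le2\gamma^{-4\eta}\}$. Flipping a bounded number of spins maps $G$ into $G^+$. Write $\|\cdot\|_+$ for the supremum over $G^+$. By (5),
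$$
\nabla^\alpha h\prec\gamma^{1+|\alpha|},\qquad \nabla^\alpha X[\sigma]\prec\gamma^{-|\alpha|}\qquad\text{on }G^+.\tag{6}
$$
Finally, let
$$\tau=S\wedge\inf\{s:\|X[\sigma(s)]\|_\infty\ge\gamma^{-\eta}\},\qquad s_*=\gamma^{-19/10}.$$

**Lemma 2.** *With overwhelming probability, $\sigma(s)\in G$ for all $s\le\tau$, and $\tau>s_*$.*

*Proof.* For $s\le\tau$ we have $\|X\|_\infty\le2\gamma^{-\eta}$. Interpolate with the trivial bounds $\|\nabla^nX\|_\infty\lesssim\gamma^{-1-n}$ for large $n$. This gives $\|\nabla^iX\|_\infty\lesssim\gamma^{-i-2\eta}$ for $i=1,2$, and hence $|c_b-1|\lesssim\gamma^{2-2\eta}$.

Let $p_s$ be the lattice heat kernel and $U=\gamma^{-2-2\eta}$. Since $\|\nabla p_s\|_1\lesssim s^{-1/2}$, we have $\|p_U*(\delta_0-J)\|_1\lesssim\gamma^\eta$. Fix an integer $n>1/\eta$. The identity
$$\sigma=\sum_{i<n}(\delta_0-J)^{*i}*h+(\delta_0-J)^{*n}*\sigma$$
gives $\|p_{nU}*\sigma(s)\|_\infty\lesssim\gamma^{1-\eta}$ for $s\le\tau$.

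Fix $s$ and $Q$, with $r=r(Q)\le1/\gamma$. Apply Duhamel's formula for $p$ to (4) on $[(s-nU)_+,s]$. On $\{s\le\tau\}$, the sum $\sum_Q\sigma(s)$ has three parts.

- The initial term is $O(r\gamma^{-\eta})$, by the last bound if $s\ge nU$ and by (H) otherwise.
- The drift from $(c_b-1)d_b$ is $O(r^2\gamma^{2-2\eta}U^{1/2})=O(r\gamma^{-3\eta})$.
- The martingale has bounded jumps and bracket at most $C\int_0^\infty\|\nabla p_{s'}*1_Q\|_2^2ds'\lesssim r^2$. By BDG it is at most $r\gamma^{-\eta}$ with overwhelming probability.

Take a union bound over $Q$ and a time grid of mesh $\gamma^{10}$. With overwhelming probability, each grid interval contains at most $\gamma^{-\eta}$ jumps. This proves the first claim.

Before $\tau$, the drift, bracket rate and jumps of $X[\sigma(s)](u)$ are all $\prec\gamma^2$. By BDG and a union bound over a net of points $u$, the field moves by $o(1)$ before $s_*\wedge\tau$. By (H) and (5), $\|X_\gamma(0)\|_\infty=O(\gamma^{-\eta/2})$. The second claim follows. ∎

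## 3. From static bounds to time averages

Let
$$\|f\|^2=\mu(f^2),\qquad \mathcal D_b(f)=\mu\big((f(\sigma^b)-f(\sigma))^2\big),\qquad \mathcal D=\sum_b\mathcal D_b.$$
For a function $V(\sigma)$, let $[V]$ be the least constant such that
$$
|\mu(Vf^2)|\le[V]\,\|f\|\,\big(\mathcal D(f)+\gamma^3\|f\|^2\big)^{1/2}\quad\text{for all $f$ supported in }G.
$$
This is a seminorm, and $[V]\le\gamma^{-3/2}\sup_G|V|$.

**Lemma 3.** *There is a deterministic $s_0\le s_*$ with the following property. Take a family of polynomially many (in $1/\gamma$) functions $V_s(\sigma)$, each continuous in $s\in[s_0,s_V]$, where $s_V\le S$. Suppose that $\int[V_s]^2ds\prec\gamma^{16/5}$ uniformly. Then, outside an event of probability $\prec\gamma^{1/20}$,*
$$
\int_{s_0}^{s_V}V_s(\sigma(s))\,ds\prec\gamma^{1/20}\quad\text{for every member with }s_V\le\tau.
$$

*Proof. Entropy.* Let $\pi$ be the uniform probability measure, and define $\mathcal D^\pi$ with $\pi$ in place of $\mu$. Let $f_s^2$ be the density of $\sigma(s)$ with respect to $\pi$, where $f_s\ge0$, and let $\mathcal H(s)$ be its entropy. The inequality $\log x\le x-1$ and (3) give
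$$
\mathcal H'(s)\le2\sum_b\pi\big(c_bf_s(\sigma)(f_s(\sigma^b)-f_s(\sigma))\big)\le-\tfrac12\mathcal D^\pi(f_s)+CN^2\gamma^2.
$$
Since $\mathcal H(0)\le N^2$, some $s_0\le s_*$ satisfies $\mathcal D^\pi(f_{s_0})\lesssim N^2/s_*$.

By [LY], the uniform measure on $n\ge2$ spins with any prescribed sum satisfies
$$\operatorname{Ent}(f^2)\le C\frac{\log n}{n}\sum_{x,y}\mathbb E\big(f(\sigma^{xy})-f(\sigma)\big)^2,$$
where $\sigma^{xy}$ exchanges the spins at $x$ and $y$. On a rectangle with sides of order $r$, decompose exchanges along coordinate paths. This gives the nearest-neighbour inequality with constant $Cr^2\log r$.

Tile $\Lambda$ by such rectangles, with $r\asymp s_*^{1/4}$. Condition on the tile sums and tensorise. For a tile sum $k$ we have $-\log\pi(\text{sum}=k)\lesssim\log r+k^2/r^2$, which is $\prec1$ on $G$. By Lemma 2 and the chain rule for entropy,
$$
\mathcal H(s_0)\prec r^2N^2/s_*+N^2/r^2\lesssim\gamma^{-61/20}.\tag{7}
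$$

*Feynman–Kac.* The generator killed outside $G$ is symmetric on $L^2(G,\mu)$. After adding the potential $\lambda V_s$, its top eigenvalue is at most $C(\lambda^2[V_s]^2+\gamma^3)$. By (6), $|\log\mu|\prec\gamma^{-3}$ on $G$. Start the process from $\pi$ at time $s_0$. Then
$$
\mathbb E_\pi\Big[e^{\lambda\int V_s\,ds};\ \sigma(s)\in G\text{ on }[s_0,s_V]\Big]\le\exp\big(C\lambda^2\alpha^2+C\gamma^{-3-c\eta}\big),
$$
where $\alpha^2\prec\gamma^{16/5}$ is the assumed bound.

Take $\lambda$ equal to a small multiple of $\pm\gamma^{-31/20}/\alpha$. Let $B$ be the event that, for some member, the path stays in $G$ on $[s_0,s_V]$ and $|\int V_s\,ds|>\gamma^{-31/20}\alpha$. We obtain $\mathbb P_\pi(B)\le\exp(-c'\gamma^{-31/10})$ with $c'>0$. The entropy inequality and (7) give
$$\mathbb P(B)\le\frac{\mathcal H(s_0)+\log2}{\log(1/\mathbb P_\pi(B))}\prec\gamma^{1/20}.$$
Lemma 2 completes the proof. ∎

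## 4. The Boltzmann–Gibbs principle

Let $E_b$ be the $\mu$-average over $\{\sigma,\sigma^b\}$. By (3) and detailed balance,
$$
E_bd_b=(1-q_b)\tanh g_b,\qquad E_b(c_bd_b)=0.\tag{8}
$$

**Lemma 4.** $\big[\sum_b(V_b-E_bV_b)\big]\lesssim\big(\sum_b\|V_b\|_+^2\big)^{1/2}$.

*Proof.* We have $\mu((V_b-E_bV_b)f^2)=\mu(V_b(f^2-E_bf^2))$. The last factor vanishes outside $G^+$ and is bounded by $|f^2(\sigma^b)-f^2(\sigma)|$. So the expression is $O(\|V_b\|_+\|f\|\mathcal D_b(f)^{1/2})$. Sum over $b$ using Cauchy–Schwarz. ∎

The next lemma gains a small factor from $q_b$. Let $D_z$ be the difference operator for flipping the spin at $z$.

**Lemma 5.** *Let $1\le L\le\gamma^{-9/5}$ be an integer. Suppose that the functions $\Gamma_b(\sigma)$ satisfy, for $b=(x,y)$,*
$$
\|\Gamma_b\|_+\le w_b,\qquad \|D_x\Gamma_b\|_++\|D_y\Gamma_b\|_+\le\gamma w_b,
$$
$$
\|D_xD_y\Gamma_b\|_+\le\gamma^2w_b,\qquad\sum_z\|D_z\Gamma_b\|_+\le Iw_b.
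$$
*Then $\sum_bq_b\Gamma_b=V'+V''$, linearly in $\Gamma$, with*
$$
[V']\lesssim L\|w\|_2,\qquad\sup_G|V''|\prec\big(\gamma^2+(1+I)L^{-2}\big)\|w\|_1.
$$

*Proof.* For each $b$, choose two disjoint squares of side $L$ that avoid $b$ and lie within distance $CL$ of it. Make the choice translation covariant. For $z$ in the first square and $z'$ in the second, let $\omega$ exchange $x\leftrightarrow z$ and $y\leftrightarrow z'$. Set
$$V_b=q_b\Gamma_b,\qquad V_b^\omega(\sigma)=V_b(\omega\sigma)\frac{\mu(\omega\sigma)}{\mu(\sigma)},\qquad V''=\sum_b\operatorname{Av}_{z,z'}V_b^\omega.$$

*The term $V'$.* We have $\mu((V_b-V_b^\omega)f^2)=\mu(V_b(f^2-f^2\circ\omega))$, and the last integrand vanishes outside $G^+$. Write $\omega$, covariantly, as a product of $O(L)$ exchanges across bonds $b_i$.

Each exchange changes every $a_{b'}$ by $O(\gamma^4)$. Starting in $G^+$, the bound $g\prec\gamma^2$ therefore persists along the sequence. By (3), $\log\mu$ changes by $\prec L\gamma^2$ in total, which is $o(1)$. Hence
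$$
|\mu((V_b-V_b^\omega)f^2)|\lesssim w_b\|f\|\Big(L\sum_i\mathcal D_{b_i}(f)\Big)^{1/2}.
$$
Summing over $b$, with the relative positions of $z,z'$ fixed, gives $CL\|w\|_2\|f\|\mathcal D(f)^{1/2}$.

*The term $V''$.* Let $\sigma\in G$. Since $J=O(\gamma^2)$,
$$\frac{\mu(\omega\sigma)}{\mu(\sigma)}=r_zr'_{z'}\big(1+O(\gamma^2)\big),\qquad r_z=e^{(\sigma_z-\sigma_x)(h_x-h_z)},$$
where $r'$ is defined with $y$ in place of $x$. By (6), $r_z-1\prec\gamma$. Thus $\operatorname{Av}_z\sigma_zr_z\prec\gamma+1/L$, and likewise for $r'$.

Up to an error $\|D_z\Gamma_b\|_++\|D_{z'}\Gamma_b\|_+$, we may compute $\Gamma_b(\omega\sigma)$ by changing only the spins at $x$ and $y$. The result has the form
$$\Gamma^0+\Gamma^1\sigma_z+\Gamma^2\sigma_{z'}+\Gamma^3\sigma_z\sigma_{z'}.$$
The coefficients do not depend on $z,z'$, and are of order $w_b,\gamma w_b,\gamma w_b,\gamma^2w_b$ respectively. Multiplying by $\sigma_z\sigma_{z'}r_zr'_{z'}$ and averaging gives $\prec(\gamma+1/L)^2w_b$. The discarded errors average to $O((\gamma^2+IL^{-2})w_b)$. ∎

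### A flow

Let $\ell\asymp\gamma^{-7/5}$ be a power of two. Fix $0\le\chi\in C_c^\infty((-3,-\frac12))$ with $\chi(-1)>0$. For $r=1,2,4,\dots,\ell$, let $\chi_r$ be the probability on $\mathbb Z$ proportional to $\chi(\cdot/r)$. Put $\chi_{1/2}=\delta_0$ and $\rho=\chi_\ell\otimes\chi_\ell$.

With $\Omega_r(n)=\sum_{i\le n}(\chi_r-\chi_{r/2})(i)$, define
$$
\theta^r_{(x,x+e_1)}=\Omega_r(x_1)\chi_{r/2}(x_2),\qquad\theta^r_{(x,x+e_2)}=\chi_r(x_1)\Omega_r(x_2),\qquad\theta=\sum_r\theta^r.
$$
Summation by parts and telescoping give, for every lattice function $f$,
$$
f_x-\sum_z\rho_zf_{x+z}=\sum_b\theta_{b-x}\nabla_bf.\tag{9}
$$
Each $\theta^r$ is supported on bonds of the closed negative quadrant within distance $5r$ of the origin. It satisfies $|\nabla^\alpha\theta^r|\lesssim r^{-1-|\alpha|}$ for $\alpha\in\{0,1\}^2$.

Put $\psi_x=\sum_z\rho_z(\sigma-h)_{x+z}$ and $m=h+\psi$. The kernel of $\psi$ is $\rho-J*\rho$, and its support has diameter $O(\ell)$. As $J$ is even, Taylor's formula gives
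$$
|\nabla^\alpha(\rho-J*\rho)|\lesssim\gamma^{4/5}\ell^{-2-|\alpha|}.\tag{10}
$$
By (5), it follows that
$$
\nabla^\alpha\psi\prec\gamma^{9/5}\ell^{-|\alpha|}\quad\text{on }G^+.\tag{11}
$$
Define the effective chemical potential and the error in the current by
$$
\mathfrak m=\sigma-h+J(0)h+\tfrac13m^3,\qquad\mathfrak e_b=c_bd_b-\nabla_b\mathfrak m.
$$
On $G^+$ we have $\mathfrak e_b\prec\gamma^2$.

**Proposition 6.** *For every deterministic function $\varphi$ on bonds,*
$$\Big[\sum_b\varphi_b\mathfrak e_b\Big]\prec\gamma^{8/5}\|\varphi^*\|_2.$$

*Proof.* We may assume that $\varphi$ lives on bonds of one direction $e$. Write $\varphi_x,a_x$ for the values at $(x,x+e)$. Write $V\equiv V'$ if $[V-V']\prec\gamma^{8/5}\|\varphi^*\|_2$. Since $\|\cdot\|_1\le\gamma^{-2}\|\cdot\|_2$,
$$
\sup_G|V|\prec\gamma^{51/10}\|\varphi^*\|_1\quad\Longrightarrow\quad V\equiv0.\tag{12}
$$
All pointwise bounds below hold on $G^+$.

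*Step 1: removing the rates.* Let
$$n_b=\nabla_b(\sigma-h)+q_ba_b=(1-2\iota)d_b-(1-q_b)g_b.$$
By (3), (6) and (8), $c_bd_b-n_b\prec\gamma^2$ and $E_bn_b\prec\gamma^6$. Lemma 4 and (12) give
$$
\sum_b\varphi_bc_bd_b\equiv\sum_b\varphi_b\big(\nabla_b(\sigma-h)+q_ba_b\big).\tag{13}
$$

*Step 2: an integration by parts.* Let $F_x=\varphi_xu_x\varsigma_x$, in one of two cases:

- (I) $u_x=a_x$ and $\varsigma_x=\sigma_{x+e}$;
- (II) $u_x=a_{x-e}m_{x-e}-\iota$ and $\varsigma_x=1$.

Regard these as quadratic polynomials on $\mathbb R^\Lambda$. Put $\partial_z=\partial/\partial\sigma_z$ and $\partial_{(x,y)}=\partial_y-\partial_x$. We claim that
$$
\sum_xF_x(\sigma_x-m_x)\equiv\sum_x\Big(\partial_x-\sum_z\rho_z\partial_{x+z}\Big)F_x.\tag{14}
$$
Put $W_b=\sum_x\theta_{b-x}F_x$. By (9), the left side of (14) equals $\sum_bW_b(n_b-q_ba_b)$, and the right side equals $\sum_b\partial_bW_b$.

We first estimate sums of the type $W_b$. Call a field $f$ *$\delta$-smooth* if $f^*\prec\delta$. By (6) and (11), $m$ is $\gamma$-smooth and $a$ is $\gamma^2$-smooth. By (10) and the bounds on $J$, applying $\partial_z$ or $D_z$ to these fields improves $\delta$ by a factor $\gamma$. Applying $\partial_b$ improves it by $\gamma^2$. By Leibniz's rule the same holds for their products.

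Let $\tilde\varphi_b$ be the sum, over dyadic $r\le\ell$, of the averages of $\varphi^*$ over the ball of radius $10r$ about $b$. Then $\|\tilde\varphi\|_p\prec\|\varphi^*\|_p$ for $p=1,2$. For $\delta$-smooth $f$,
$$
\sum_x\theta_{b-x}\varphi_xf_x\sigma_{x+e}\prec\delta\gamma\ell\,\tilde\varphi_b,\qquad\sum_x|\theta_{b-x}\varphi_xf_x|\prec\delta\ell\,\tilde\varphi_b.\tag{15}
$$
The first bound is (5), applied to each $\theta^r$ at scale $\min(r,1/\gamma)$. The second follows from the size of $\theta^r$.

The field $u$ is $\gamma^2$-smooth in case (I) and $\gamma^3$-smooth in case (II). Moreover, $x+e$ is never an endpoint of $b$ when $\theta_{b-x}\ne0$. So derivatives and flips at the endpoints of $b$ do not act on the factors $\varsigma_x$ in $W_b$. In both cases (15) gives
$$
W_b\prec\gamma^{8/5}\tilde\varphi_b,\qquad\partial_b^2W_b\prec\gamma^{28/5}\tilde\varphi_b.\tag{16}
$$

Suppose $d_b\ne0$. On $\{\sigma,\sigma^b\}$ write $W_b=W^\circ+\frac12d_bW'$, with $W^\circ$ and $W'$ constant. Taylor's formula gives $W'=\partial_bW_b+O(|\partial_b^2W_b|)$. By (8), $E_b(d_bn_b)-4\prec\gamma^4$. Together with $E_bn_b\prec\gamma^6$ and (16), this yields
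$$
E_b(W_bn_b)-(1-q_b)\partial_bW_b\prec\gamma^{28/5}\tilde\varphi_b.
$$
If $d_b=0$, both terms vanish. By Lemma 4, (16) and (12),
$$
\sum_bW_b(n_b-q_ba_b)\equiv\sum_b\partial_bW_b-\sum_bq_b\Gamma_b,\qquad\Gamma_b=\partial_bW_b+a_bW_b.
$$

It remains to discard the last sum. We have
$$\Gamma_b=\sum_x\theta_{b-x}\varphi_x(\partial_bu_x+a_bu_x)\varsigma_x.$$
By (15), $\Gamma_b\prec\gamma^{18/5}\tilde\varphi_b$, and each flip at an endpoint of $b$ gains a factor $\gamma$. For general $z$, $D_z\Gamma_b$ vanishes unless $z$ is within $C\ell$ of $b$, and
$$D_z\Gamma_b\prec\gamma^{23/5}\tilde\varphi_b+\gamma^4|\theta_{b-z+e}\varphi_{z-e}|.$$
The second term comes from flipping $\varsigma_{z-e}$. Consequently
$$\sum_z\|D_z\Gamma_b\|_+\prec(\ell^2\gamma^{23/5}+\ell\gamma^4)\tilde\varphi_b\prec\gamma^{9/5}\tilde\varphi_b.$$
Lemma 5 therefore applies with $w_b\prec\gamma^{18/5}\tilde\varphi_b$ and $I\asymp L\asymp\gamma^{-9/5}$. It gives $[V']\prec\gamma^{9/5}\|\varphi^*\|_2$ and $\sup_G|V''|\prec\gamma^{27/5}\|\varphi^*\|_1$. This proves (14).

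*Step 3: conclusion.* Write $y=x+e$. The support of $\rho$ lies at distance at least $\ell/2\gg1/\gamma$ from the origin. So the derivatives weighted by $\rho$ in (14) annihilate $a_x$ and $\sigma_y$. Also $\partial_xa_x=-\iota$ and $\partial_ya_x=\iota$.

Apply case (I), and then case (II) with $\varphi$ shifted by $e$:
$$
\sum_x\varphi_xa_x\sigma_x\sigma_y\equiv\sum_x\varphi_x(a_xm_x-\iota)\sigma_y\equiv\sum_x\varphi_x\big(a_xm_xm_y-\iota(m_y-m_x)+\bar c\,a_x\big).
$$
Here $\bar c=(\partial_y-\sum_z\rho_z\partial_{y+z})m_x=J(0)+O(\gamma^{18/5})$, by (10). Further, $\iota(m_y-m_x)\prec\gamma^6$. Finally, for $b=(x,y)$, (11) gives
$$
a_xm_xm_y-\tfrac13\nabla_b(m^3)=-\tfrac13(\nabla_bm)^3-m_xm_y\nabla_b\psi\prec\gamma^{26/5}.
$$
All these errors satisfy (12). Combining with (13) proves the proposition. ∎

## 5. The residual and its law

### The nonlocal equation

Let
$$\lambda_\gamma(k)=\gamma^{-2}|k|^2(1-\hat K(\gamma k))\asymp|k|^4(1+\gamma|k|)^{-2},$$
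and let $P_t$ be the Fourier multiplier $e^{-t\lambda_\gamma}$. Let $\Delta_j$ be the Littlewood–Paley blocks. We have $|\partial^\alpha\lambda_\gamma(k)|\lesssim|k|^{-|\alpha|}\lambda_\gamma(k)$ on $\mathbb R^2\setminus\{0\}$. Integration by parts in the kernel gives, for $j\ge0$ and $1\le p\le\infty$,
$$
\|P_t\Delta_jf\|_p\lesssim e^{-c't\lambda_j}\|\Delta_jf\|_p,\qquad\lambda_j=2^{4j}(1+\gamma2^j)^{-2}.\tag{17}
$$
Define
$$
\mathcal I_\gamma f(t)=\int_0^tP_{t-t'}\Delta K_\gamma*f(t')\,dt',\qquad Z^{\rm g}_\gamma(t)=\sqrt2\int_0^tP_{t-t'}K_\gamma*\nabla\!\cdot\xi(dt').
$$

For a space-time point $\mathsf x=(t,u)$, put
$$
\varphi^{\mathsf x}_b(s)=-\gamma^3\,\nabla_b\big[x\mapsto(P_{t-\gamma^6s}K_\gamma)(u-\gamma^2x)\big]\,1_{\gamma^6s\le t}.
$$
Thus $\gamma^{-5}\varphi_b^{\mathsf x}$ is the average of a partial derivative of $P_{t-\gamma^6s}K_\gamma$ over a segment of length $\gamma^2$. By (17) and Plancherel, for $n\ge1$,
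$$
\|\nabla^nP_tK_\gamma\|_p\lesssim\gamma^{-n-2+2/p},\qquad\int_0^T\|\nabla^nP_tK_\gamma\|_2^2dt\lesssim\gamma^{2-2n}\log\tfrac1\gamma.
$$
Each derivative costs $1/\gamma$, whereas the mesh is $\gamma^2$. Comparing sums with integrals cell by cell therefore gives
$$
\|\varphi^{\mathsf x}\|_\infty\lesssim\gamma^2,\qquad\|\varphi^{\mathsf x}\|_1\lesssim1,\qquad\int_0^S\|(\varphi^{\mathsf x})^*\|_2^2ds\lesssim\log\tfrac1\gamma,\tag{18}
$$
$$
2\int_0^S\sum_b\varphi_b^{\mathsf x}\varphi_b^{\mathsf y}\,ds=\mathbb E\,Z^{\rm g}_\gamma(\mathsf x)Z^{\rm g}_\gamma(\mathsf y)+O\big(\gamma\log\tfrac1\gamma\big).\tag{19}
$$

Let $\tilde M_b$ equal $M_b$ until $\tau$. After $\tau$, continue it by $\sqrt2$ times an independent Brownian motion, one for each bond. Set
$$Z_\gamma(\mathsf x)=\sum_b\int_0^S\varphi_b^{\mathsf x}\,d\tilde M_b.$$

**Proposition 7.** *For $t\le\gamma^6\tau$,*
$$
X_\gamma=P_tX_\gamma(0)+Z_\gamma+R_\gamma+\mathcal I_\gamma\big(\tfrac13H_3(X_\gamma,\mathfrak c_\gamma)-AX_\gamma\big),\tag{20}
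$$
*where $\sup_{t\le\gamma^6\tau}\|R_\gamma(t)\|_\infty\prec\gamma^{1/20}$ with probability tending to one.*

*Proof.* Put $\mathcal Kf=\gamma^4\sum_xK_\gamma(\cdot-\gamma^2x)f_x$ and $\Theta=\gamma^{-3}\mathcal K\mathfrak m$. Let $\Delta^\gamma$ be the finite-difference Laplacian of mesh $\gamma^2$. By (4),
$$
dX_\gamma=\Delta^\gamma\Theta\,dt+\gamma^{-1}\mathcal K\operatorname{div}(\mathfrak e\,ds+dM).
$$
On $G$, (11) and the choice of $\beta$ give
$$
\gamma^{-3}\mathfrak m_x=\gamma^{-3}\sigma_x+\big(-\gamma^{-2}X+\tfrac13X^3-(\mathfrak c_\gamma+A)X\big)(\gamma^2x)
$$
up to an error $\prec\gamma^{4/5}$. By Poisson summation, $\mathcal K$ acts on samples of $X$ and $X^3$ as convolution with $K_\gamma$. The error and all its derivatives are smaller than any power of $\gamma$. Hence
$$
\Theta=\gamma^{-2}(X-K_\gamma*X)+K_\gamma*\big(\tfrac13H_3(X,\mathfrak c_\gamma)-AX\big)+\Theta',
$$
with $\nabla^n\Theta'\prec\gamma^{4/5-n}$ and $\nabla^n\Theta\prec\gamma^{-2-n}$.

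Duhamel's formula gives (20), with two contributions to $R_\gamma$. The first comes from the mean-zero forcing $\Delta\Theta'+(\Delta^\gamma-\Delta)\Theta$. By (17) and Lemma 2, it is
$$
\prec\sum_{j\ge0}\lambda_j^{-1}\big(2^{2j}\gamma^{4/5}+2^{4j}\gamma^2\big)(1+\gamma2^j)^{-3}\prec\gamma^{4/5}.
$$

The second is $\int\sum_b\varphi_b^{\mathsf x}\mathfrak e_b\,ds$. Times $s\le s_0$ contribute $\prec s_*\gamma^2=\gamma^{1/10}$. For later times, Proposition 6 and (18) allow us to apply Lemma 3 on a polynomially fine net of points $\mathsf x$. The integral is Lipschitz in $\mathsf x$ with a constant polynomial in $1/\gamma$, so the bound extends to all $\mathsf x$. ∎

### The noise

**Lemma 8.** *For each $n$, uniformly in $\mathsf x_1,\dots,\mathsf x_n$,*
$$\mathbb E\prod_iZ_\gamma(\mathsf x_i)-\mathbb E\prod_iZ^{\rm g}_\gamma(\mathsf x_i)\prec\gamma^{1/40}.$$

*Proof.* By polarisation, it suffices to compare the moments of a signed sum $\sum_i\pm Z_\gamma(\mathsf x_i)$. This is the terminal value of the martingale $\mathcal N=\sum_b\int\varphi_b\,d\tilde M_b$, where $\varphi=\sum_i\pm\varphi^{\mathsf x_i}$. Let $\mathsf v$ be the variance of the corresponding Gaussian sum. By (18), $\mathcal N$ has bracket $O(\log\frac1\gamma)$ and jumps $O(\gamma^2)$. Its moments are therefore bounded by powers of $\log\frac1\gamma$.

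By (3), (4) and (19),
$$\langle\mathcal N\rangle_S=\mathsf v-2\int_0^\tau\sum_b\varphi_b^2q_b\,ds+O\big(\gamma\log\tfrac1\gamma\big).$$
Times $s\le s_0$ contribute $O(\gamma^{1/10})$ to the integral. For later times, apply Lemma 5 with $\Gamma_b=w_b=\varphi_b^2$, $I=0$ and $L\asymp\gamma^{-1/4}$. It gives
$$[V']\lesssim\gamma^{7/4}\|\varphi\|_2,\qquad \sup_G|V''|\prec\gamma^{1/2}\|\varphi\|_2^2.$$
Apply Lemma 3 to $V'$, with upper limits in a fine grid. Its proof is unaffected by the finitely many discontinuities of $\varphi$ in $s$. We obtain $\langle\mathcal N\rangle_S-\mathsf v\prec\gamma^{1/20}$ outside an event of probability $\prec\gamma^{1/20}$.

Since $(\partial_c+\frac12\partial_x^2)H_j=0$, the drift in Itô's formula for $H_j(\mathcal N,\langle\mathcal N\rangle)$ contains only terms of order at least three in the jumps. Thus $\mathbb EH_j(\mathcal N_S,\langle\mathcal N\rangle_S)\prec\gamma^2$ for $j\ge1$. By Cauchy–Schwarz, $\mathbb EH_j(\mathcal N_S,\mathsf v)\prec\gamma^{1/40}$. Expanding $x^n$ in the polynomials $H_j(x,\mathsf v)$ finishes the proof. ∎

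Let $\mathcal Y$ be the separable Fréchet space $\bigcap_{p<\infty,\,\kappa>0}L^p([0,T];\mathcal C^{-\kappa})^3$. Freeze $R_\gamma$ after time $\gamma^6\tau$, and put
$$
\zeta_\gamma=P_tX_\gamma(0)+Z_\gamma+R_\gamma,\qquad\mathbf z_\gamma=\big(H_n(\zeta_\gamma,\mathfrak c_\gamma)\big)_{n=1,2,3}.
$$

**Proposition 9.** *For every $\kappa>0$, $(\zeta_\gamma,\mathbf z_\gamma)$ converges in law to $(\zeta,\mathbf z)$ in $D([0,T];\mathcal C^{-\kappa})\times\mathcal Y$. Moreover, $\sup_t\|\zeta_\gamma(t)\|_\infty\le\gamma^{-\kappa}$ with probability tending to one.*

*Proof.* We may assume that $\kappa$ is small.

*Convergence of $Z_\gamma$.* By (19), the martingale with terminal value $\Delta_j(Z_\gamma(t)-Z_\gamma(t'))(u)$ has bracket at most $C\min(1,2^{4j}|t-t'|)+C\gamma^{1/2}$. BDG and Besov embedding give, for large $p$,
$$
\big(\mathbb E\|Z_\gamma(t)-Z_\gamma(t')\|^p_{\mathcal C^{-\kappa}}\big)^{1/p}\lesssim|t-t'|^{\kappa/8}+\gamma^{1/4}.
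$$
By Kolmogorov's criterion, the linear interpolations of $Z_\gamma$ on a time grid of mesh $\gamma^{100}$ are tight in $C([0,T];\mathcal C^{-2\kappa})$.

To control oscillations between grid points, use
$$Z_\gamma(t)=\gamma^{-1}\mathcal K\operatorname{div}\tilde M(\gamma^{-6}t)-\int_0^t\lambda_\gamma Z_\gamma\,dt'.$$
By BDG, $\nabla^nZ_\gamma(t,u)$ has all $L^p$ norms $\prec\gamma^{-n}$. On a grid interval, the increments of the first term and of its gradient have maximal $L^p$ norms $O(\gamma)$. By Sobolev embedding and a union bound, with overwhelming probability $Z_\gamma$ oscillates by at most $\gamma^{1/2}$ in supremum norm on every grid interval.

So $Z_\gamma$ is tight. Lemma 8 and the method of moments identify its limit as $Z$. The pointwise moment bounds, on a polynomially fine net, also give $\sup_t\|Z_\gamma(t)\|_\infty\le\gamma^{-\kappa}$ with overwhelming probability.

*Wick powers.* For even $p$ and $n\le3$, consider
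$$
\mathbb E\int_0^T\big\|(1-\Delta)^{-\kappa/2}\big(H_n(Z_\gamma,\mathfrak c_\gamma)-H_n(\Pi_LZ_\gamma,\mathfrak c^L)\big)\big\|_p^p\,dt.\tag{21}
$$
The kernels of $(1-\Delta)^{-\kappa/2}$ and $\Pi_L$ are integrable. For fixed $L$, (21) is therefore an integral of moments of $Z_\gamma$ of degree at most $3p$, against measures whose total variation is bounded by a power of $\log\frac1\gamma$. By Lemma 8, replacing $Z_\gamma$ by $Z_\gamma^{\rm g}$ changes (21) by $o(1)$.

The Gaussian expression tends to zero as $\gamma\to0$ and then $L\to\infty$, by the usual construction of Wick powers [DD]. Indeed, the Fourier modes of $Z_\gamma^{\rm g}(t)$ and of $\Pi_LZ(t)$ converge in $L^2$ to those of $Z(t)$, with variances at most $C|k|^{-2}$. In both cases, the subtracted constant minus the true variance is $O(1+|\log t|)$ and tends to $\sum_{k\ne0}|k|^{-2}e^{-2t|k|^4}$. Wick's formula, dominated convergence and hypercontractivity then apply.

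For fixed $L$, $H_n(\Pi_LZ_\gamma,\mathfrak c^L)$ is a continuous function of $Z_\gamma$. Hence $(H_n(Z_\gamma,\mathfrak c_\gamma))_{n\le3}$ converges in law in $\mathcal Y$, jointly with $Z_\gamma$.

*Initial data and remainder.* Let $Y_\gamma=P_tX_\gamma(0)$. By (H) and (17), $Y_\gamma\to e^{-t\Delta^2}X_0$ in $C([0,T];\mathcal C^{-\kappa})$, and in $L^p([0,T];\mathcal C^\alpha)$ whenever $0<\alpha<1/p$. The formula
$$H_n(Y+Z,c)=\sum_i\binom niY^iH_{n-i}(Z,c)$$
and the Besov product estimate [BCD] give the asserted convergence with $R_\gamma$ omitted.

Also $\sup_t\|Y_\gamma\|_\infty\lesssim\gamma^{-\kappa}$ for every $\kappa$, by (H), (17) and the trivial bound $\|\nabla X_\gamma(0)\|_\infty\lesssim\gamma^{-2}$. By Proposition 7, adding $R_\gamma$ therefore changes each Hermite polynomial by $o(1)$ in supremum norm, in probability. ∎

## 6. Inverting the data map

Write (2) as $v=\mathcal I_0F(\mathbf z,v)$. The proof below splits frequencies at a level depending on the size of the solution, a device also used in [GH].

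**Proposition 10.** *For every $\mathbf z\in\mathcal Y$, equation (2) has a unique solution $\mathcal S\mathbf z\in C([0,T];H^{3/2})$.*

*Suppose further that $\mathbf z_n\to\mathbf z$, $0\le\gamma_n\to0$ and $T_n\le T$. If $v_n\in C([0,T_n];H^{3/2})$ solves $v_n=\mathcal I_{\gamma_n}F(\mathbf z_n,v_n)$, then*
$$\sup_{[0,T_n]}\|v_n-\mathcal S\mathbf z\|_{H^{3/2}}\to0.$$
*In particular, $\mathcal S$ is continuous.*

*Proof.* Let $\kappa>0$ be small. Below, $a(t)\ge1$ denotes a function lying in every $L^p$, $p<\infty$, and depending on $\mathbf z$ and $\kappa$.

*Local theory.* Since $\hat K$ decays rapidly, for $0\le\alpha<2-\kappa$ and uniformly in $\gamma\ge0$,
$$
\|\mathcal I_\gamma f(t)\|_{H^\alpha}\lesssim\int_0^t(t-t')^{-(2+\alpha+\kappa)/4}\|f(t')\|_{H^{-\kappa}}dt'.\tag{22}
$$
Also $\|zf\|_{H^{-\kappa}}\lesssim\|z\|_{\mathcal C^{-\kappa/2}}\|f\|_{H^\kappa}$. Contraction gives a unique maximal solution in $H^{3/2}$, which has mean zero. Since $\|F\|_{H^{-\kappa}}\lesssim a(1+\|v\|_{H^1})^3$, a bound in $H^1$ suffices for global existence.

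*The $H^{-1}$ bound.* Put $g=F-\frac13v^3$ and $\mathcal E=1+\|\nabla v\|_2^2+\|v\|_4^4$. Testing with $(-\Delta)^{-1}v$ gives
$$
\tfrac12\tfrac d{dt}\|v\|_{\dot H^{-1}}^2+\|\nabla v\|_2^2+\tfrac13\|v\|_4^4=-\langle g,v\rangle.
$$
For $n\le3$, we have $\|v^n\|_1\lesssim\mathcal E^{3/4}$ and $\|v^n\|_{W^{1,1}}\lesssim\mathcal E$. Interpolation and duality between $B^\kappa_{1,1}$ and $\mathcal C^{-\kappa}$ give $|\langle g,v\rangle|\lesssim a\,\mathcal E^{(3+\kappa)/4}$. By Young's inequality, $\|v\|_{\dot H^{-1}}$ stays bounded.

*The $H^1$ bound.* Fix $T'$ below the maximal time, and let
$$R=\sup_{[0,T']}\big(1+\|\nabla v\|_2+\|v\|_4^2\big).$$
A bound by $R^{\alpha+}$ means a bound by $C_\varepsilon R^{\alpha+\varepsilon}$ for every $\varepsilon>0$, uniformly in $T'$.

Interpolating $\|v^2\|_2\le R$ and $\|v^2\|_{H^{1/2}}\lesssim R^2$ gives $\|g\|_{H^{-\kappa}}\lesssim aR^{1+2\kappa}$. Split $g=g_<+g_>$ at frequency $R^{4/5}$, and let $w=\mathcal I_0g_>$. By (22), $\|w\|_{H^\alpha}\lesssim R^{1-\frac45(2-\alpha)+}$ for $\alpha<2$. Thus
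$$
\|w\|_{\dot H^{-1}}\lesssim1,\qquad\|w\|_\infty+\|w\|_{H^1}\lesssim R^{1/5+},\qquad\|\nabla w\|_4\lesssim R^{3/5+}.\tag{23}
$$

The function $y=v-w$ satisfies $y(0)=0$ and
$$
\partial_ty=\Delta(\mathsf p+f),\qquad\mathsf p=-\Delta y+\tfrac13y^3,\qquad f=g_<+y^2w+yw^2+\tfrac13w^3.
$$
Linear regularity gives $y\in L^2_tH^3\cap H^1_tH^{-1}$, which justifies the energy identity. With $E=\frac12\|\nabla y\|_2^2+\frac1{12}\|y\|_4^4$ and $D=\|\nabla\mathsf p\|_2$, it yields
$$E'\le-\tfrac12D^2+\tfrac12\|\nabla f\|_2^2.$$

The $H^{-1}$ bounds give $2E\le\langle\mathsf p,y\rangle\lesssim D$. Moreover,
$$\|y\nabla y\|_2^2\le\langle\nabla y,\nabla\mathsf p\rangle\lesssim RD.$$
Ladyzhenskaya's inequality then gives $\|y^2\|_4\lesssim R+R^{3/4}D^{1/4}$. Using (23),
$$
\|\nabla f\|_2\lesssim aR^{9/5+}+R^{1/5+}(RD)^{1/2}+\big(R+R^{3/4}D^{1/4}\big)R^{3/5+}.
$$
By Young's inequality, $\|\nabla f\|_2\le\frac12D+aR^{9/5+}$. Hence, for some $c'>0$,
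$$E'+c'E^2\le Ca^2R^{19/5}.$$

Use $E^2\ge2R^{19/10}E-R^{19/5}$ and integrate. Since $a$ lies in every $L^p$, Hölder's inequality gives
$$
E(t)\lesssim R^{19/5}\int_0^te^{-2c'R^{19/10}(t-t')}a(t')^2dt'\lesssim R^{19/10+}.
$$
With (23), this shows $R^2\lesssim R^{19/10+}$. So $R$ is bounded independently of $T'$, and the solution is global.

*Stability.* For large $p$, $\mathcal I_\gamma\to\mathcal I_0$ in operator norm from $L^p_tH^{-\kappa}$ to $C_tH^{3/2}$. Indeed, the symbols converge at each frequency, and (22) with $\alpha=7/4$ controls high frequencies uniformly.

Let $\delta_n=\|v_n-\mathcal S\mathbf z\|_{H^{3/2}}$. Until $\delta_n$ reaches $1$, (22) and Hölder's inequality give
$$\delta_n(t)^p\le o(1)+C\int_0^ta^p\delta_n^p\,dt'.$$
Gronwall's lemma and continuity finish the proof. ∎

## 7. Proof of Theorem 1

By (20) and the binomial formula for $H_3$, the function $v_\gamma=X_\gamma-\zeta_\gamma$ is continuous on $[0,\gamma^6\tau]$ and satisfies
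$$v_\gamma=\mathcal I_\gamma F(\mathbf z_\gamma,v_\gamma).$$
The data $\mathbf z_\gamma$ are tight by Proposition 9. The convergence in Proposition 10 is uniform over compact sets of data, by a subsequence argument. Therefore
$$
\sup_{t\le\gamma^6\tau}\|v_\gamma(t)-\mathcal S\mathbf z_\gamma(t)\|_{H^{3/2}}\to0\quad\text{in probability.}
$$

In particular, $\sup_{t\le\gamma^6\tau}\|v_\gamma\|_\infty$ is bounded in probability. By Proposition 9, $\sup_t\|\zeta_\gamma\|_\infty\le\gamma^{-\eta/2}$ with probability tending to one. On $\{\tau<S\}$, however, $\|X_\gamma(\gamma^6\tau)\|_\infty\ge\gamma^{-\eta}$. Hence $\mathbb P(\tau<S)\to0$.

Thus $X_\gamma-(\zeta_\gamma+\mathcal S\mathbf z_\gamma)\to0$ in probability, uniformly on $[0,T]\times\mathbb T^2$. By Proposition 9 and the continuity of $\mathcal S$, $X_\gamma$ converges in law to $\zeta+\mathcal S\mathbf z$, which is the solution of (1). ∎
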